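\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\hcl}{\widehat{\operatorname{cl}}}

\title{Dirac Oscillators and Weak Limits of Manifolds with $\scal\geq\kappa$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study limits of Riemannian $n$-manifolds that are almost isometric to a fixed manifold outside regions of small volume. Using a Dirac operator with a vector-valued potential, we prove that

{\it lower bounds on scalar curvature pass to the limit along maps $f_k:X_k\to X$ of non-zero degree from spin manifolds, provided the integral of $1+|df_k|^p+|\Lambda^{n-1}df_k|^2$ over these regions tends to zero for some $p>3-2/n$.}

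This fails for $p=3-2/n$. As a consequence, in all dimensions and with no spin assumption, uniform convergence in Gromov's $C^0$-limit theorem can be replaced by convergence in measure with any fixed bi-Lipschitz bound, or merely with an $L^{(n+1)/2}$-bound (for $n\ge 3$) on the metrics and their inverses.
\end{abstract}

\section{Limits with Defects.}

Throughout, $n\geq3$, Riemannian metrics are at least $C^2$-smooth, and completeness is not assumed.

Let $f$ be a smooth map between oriented Riemannian $n$-manifolds, and let $\sigma_1\geq\dots\geq\sigma_n$ be the singular values of $df$. We write
$$|df|=\sigma_1,\qquad |\Lambda^{n-1}df|=\sigma_1\cdots\sigma_{n-1},$$
and $J=\pm\sigma_1\cdots\sigma_n$ for the Jacobian. The {\it distortion} $\dis(f)$ is the pointwise distance, in the operator norm, from $df$ to the orientation preserving linear isometries. Put
$$e_p(f)=1+|df|^p+|\Lambda^{n-1}df|^2 .$$

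Let $(X_k,g_k)$ and $(X,g)$ be oriented $n$-manifolds without boundary, with $X$ connected. Say that the $X_k$ {\it $p$-converge} to $X$ along smooth maps $f_k:X_k\to X$ if

$\bullet_{deg}$ the maps $f_k$ are proper and have non-zero degrees;

$\bullet_{def}$ for every compact $Y\subset X$ and every $\varepsilon>0$,
$$\int_{f_k^{-1}(Y)\cap\{\dis(f_k)>\varepsilon\}}e_p(f_k)\,d\vol_{g_k}\to0 .$$

We call the sets $\{\dis(f_k)>\varepsilon\}$ {\it defects}. They may contain long wells, thin necks and short cuts, and their images may become dense in $X$.

\subsection{The $p$-Limit Theorem.}

Gromov \cite{G1} proved that the inequality $\scal\geq\kappa$, for a continuous function $\kappa$, is preserved under $C^0$-limits of $C^2$-metrics. Bamler \cite{Bam} gave a proof by Ricci flow, and Huang and Lee \cite{HL} treated integral lower bounds. Gromov then asked \cite[3.1.3]{G2} whether convergence in measure suffices, at least under a uniform bi-Lipschitz bound. A parallel question concerns metrics $g_k\geq g$ with converging volumes \cite{Sor}.

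The first question was answered for bi-Lipschitz constants {\it close to one} by Mazurowski and Yao \cite{MY1} for $n=3$, and by Lee \cite{Lee} for all $n$. For {\it closed $3$-manifolds}, Mazurowski and Yao answered the second question in \cite{MY2}, and the first one, with $\kappa=0$ and any bi-Lipschitz constant, in \cite{MY3}. In \cite{MY3} they also showed that convergence in measure alone is insufficient. They further treated $L^P$-convergence of $g_k$ and $g_k^{-1}$ for large $P$ under an almost Euclidean entropy bound, and asked whether this bound can be dropped.

\medskip
\textbf{$p$-Limit Theorem.} {\it Let $p>3-\frac2n$, and let spin manifolds $(X_k,g_k)$ $p$-converge to $(X,g)$ along maps $f_k$. Let $\kappa$ be a continuous function on $X$ such that $\scal_{g_k}\geq\kappa\circ f_k$ or, more generally,
\begin{equation}\label{curv}
\int_{f_k^{-1}(Y)}(\kappa\circ f_k-\scal_{g_k})_+^{p/2}\,d\vol_{g_k}\to0\quad\mbox{for all compact }Y\subset X.
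\end{equation}
Then $\scal_g\geq\kappa$.}

\medskip
The proof has three parts. In section 2 we show that a certain differential inequality has no solutions on a manifold that maps to a ball with non-zero degree. In section 3 we solve this inequality on a small ball in $X$ where $\scal_g<\kappa$, and pull the solution back to $X_k$. There it may fail on the defects, and in section 4 we repair it by making the potential of the Dirac operator large around them.

\subsection{Convergence in Measure and Almost Short Maps.}

\textbf{Measure Limit Corollary.} {\it Let $X$ be any $n$-manifold, and let metrics $g_k$ with $\scal_{g_k}\geq\kappa$ converge locally in measure to $g$. Then $\scal_g\geq\kappa$ in each of the following cases.

$\bullet_1$ The $g_k$ and $g_k^{-1}$ are bounded in $L^P_{loc}$ for some $P>\frac{n+1}2-\frac1n$. For instance, the $g_k$ are uniformly bi-Lipschitz to $g$.

$\bullet_2$ The manifold $X$ is closed, $g_k\geq cg$ for a constant $c>0$, and $\vol(X,g_k)\to\vol(X,g)$.}

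\medskip
{\it Proof.} Apply the theorem to the identity maps of a small ball in $X$. It is enough to see that the densities $e_p\,d\vol_{g_k}/d\vol_g$ are uniformly integrable.

Let $L_k(x)\geq1$ be the least number with $L_k^{-1}g\leq g_k\leq L_kg$ at $x$. Since $d\vol_{g_k}/d\vol_g=(\sigma_1\cdots\sigma_n)^{-1}$, these densities are at most $2L_k^{n/2}+L_k^{(n+p-2)/2}$. In case $\bullet_1$ both exponents are less than $P$ when $p$ is close to $3-\frac2n$. In case $\bullet_2$ the functions $e_p$ are uniformly bounded, and the volume densities converge in $L^1$ by Scheff\'e's lemma. QED.

\medskip
\textbf{Volume Limit Corollary.} {\it Let $X_k$ be closed spin $n$-manifolds, and let $X$ be a closed connected oriented $n$-manifold. Let $f_k:X_k\to X$ be smooth surjective $L_k$-Lipschitz maps, where $L_k\to1$ and $\vol(X_k)\to\vol(X)$. If $\scal_{g_k}\geq\kappa\circ f_k$, then $\scal_g\geq\kappa$.}

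\medskip
{\it Proof.} For large $k$ we have $\int|J|<2\vol(X)$, so some regular value has exactly one preimage. Thus $\deg f_k=1$ for a suitable orientation, and the non-negative function $L_k^n-J$ has integral $L_k^n\vol(X_k)-\vol(X)\to0$. Since $\sigma_1\leq L_k$, this function is bounded away from zero on $\{\dis(f_k)>\varepsilon\}$ for large $k$. Hence the volume of this set tends to zero, while $e_p$ stays bounded. QED.

\medskip
{\it Remarks.} (a) Case $\bullet_1$ answers Gromov's bi-Lipschitz question in all dimensions. (Surfaces are covered by multiplying by a circle.) It also answers the question from \cite{MY3} in the stated range, which is $P>5/3$ for $n=3$.

(b) If $g_k\geq(1-o(1))g$ on a closed manifold and the volumes converge, then $g_k\to g$ in measure, so $\bullet_2$ applies. For $n=3$, the second corollary is the orientable case of the theorem in \cite{MY2}.

\subsection{Sharpness of the Exponent.}

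{\it The theorem is false for $p=3-\frac2n$, even when $\scal_{g_k}=\kappa=0$.}

\medskip
The example is made of negative mass Schwarzschild singularities (see \cite{BJ} for their geometry). Fix, for the rest of the paper, a smooth non-increasing function $\alpha$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

Let $h\geq0$ be a non-zero smooth function with compact support on $X=\R^n$, and let $z_j$ be the points of $k^{-1}\mathbb Z^n$ where $h>0$. Put
$$u=1-\epsilon\, h*|z|^{2-n},\qquad u_k=1-\epsilon k^{-n}\sum_jh(z_j)|z-z_j|^{2-n}.$$
Choose $\epsilon>0$ so that $u\geq1/2$ and, by Sard's theorem, so that $0$ is a regular value of all $u_k$. The metric $g=u^{4/(n-2)}dz^2$ has negative scalar curvature where $h>0$. The metrics $g_k=u_k^{4/(n-2)}dz^2$ on $X_k=\{u_k>0\}$ are scalar flat.

Let $r_k=k^{-(n-1)/(n-2)}$. Outside the balls $B(z_j,r_k)$ we have $u_k\to u$ uniformly. Indeed, $u_k$ is a Riemann sum, and the points $z_j$ within a fixed distance $R$ of $z$ contribute $O(R^2+k^{-n}r_k^{2-n})=O(R^2+k^{-1})$ to it.

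Let $L$ be a smooth function on $(0,\infty)$ that vanishes on $[1/4,\infty)$ and equals $\log|\log u|$ for $u$ near $0$. For large $k$, let $f_k$ be the identity outside the disjoint balls $B(z_j,2r_k)$, and inside them put
$$f_k(z)=z_j+\big(1-\alpha(|z-z_j|/r_k-1)\big)(z-z_j)+\epsilon_kL(u_k(z))e_1,\qquad\epsilon_k>0 .$$
This map is smooth and proper, and has degree one. Outside the balls its distortion tends to zero uniformly. The total volume of the balls tends to zero, and $e_p$ is uniformly bounded where $r_k\leq|z-z_j|\leq2r_k$.

On the inner balls $df_k$ has rank at most one, so $\Lambda^{n-1}df_k=0$. Since $2(n-p)/(n-2)=p-1$ for our $p$, the coarea formula bounds the integral of $|df_k|^p$ over these balls by
$$C_k\epsilon_k^p\int_0^{1/4}|L'(u)|^pu^{p-1}du<\infty ,$$
where $C_k$ does not depend on $\epsilon_k$. Hence the $X_k$ $p$-converge to $X$ if $\epsilon_k\to0$ fast enough.

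\medskip
{\it Remark.} These $X_k$ are incomplete. A variant shows that the exponent in \eqref{curv} cannot be taken below $\frac32-\frac1n$, even for complete $X_k$ and uniformly Lipschitz $f_k$. Take $X_k=\R^n$, drop the term with $L$, and replace $u_k$ by $\epsilon_k\Psi(u_k/\epsilon_k)$. Here $\Psi>0$ is smooth, $\Psi(u)=1$ for $u\leq0$, and $\Psi(u)=u$ for $u\geq2$. The curvature is then at most $C_k\epsilon_k^{-2n/(n-2)}$ in absolute value, and is supported on a set of volume at most $C_k\epsilon_k^{(3n-2)/(n-2)}$. So $\int|\scal|^{p/2}$ can be made arbitrarily small when $p<3-\frac2n$.

\section{Dirac Operators with Vector Potentials.}

A {\it triple} $T=(F,H,Z)$ on a Riemannian $n$-manifold $\Omega$ consists of $C^1$-maps $F,H:\Omega\to\R^n$ and a $C^1$ vector field $Z$. Let $F\otimes Z$ be the linear map $e\mapsto\langle Z,e\rangle F$, let $|\cdot|_1$ denote the sum of the singular values, and set
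$$\cS(T)=\dv Z+2\langle F,H\rangle-\tfrac{n-1}n\big(|F|^2+|Z|^2\big)-\big|dH+\tfrac2nF\otimes Z\big|_1 .$$
Since $2|H\otimes Z|_1\leq|H|^2+|Z|^2$, we have
\begin{equation}\label{S0}
\cS(H,H,Z)\geq\cS_0(H,Z):=\dv Z-|Z|^2+|H|^2-|dH|_1 .
\end{equation}

{\it Example.} On $\R^n$, both sides vanish for $H=Z=\lambda z$, $\lambda>0$. This corresponds to the ground state $e^{-\lambda|z|^2/2}$ of Witten's oscillator \cite{W}.

\subsection{The Degree Obstruction.}

\textbf{Obstruction Lemma.} {\it Let $\Omega$ be a compact spin $n$-manifold with a smooth metric, and let $N:\partial\Omega\to S^{n-1}$ be a smooth map of non-zero total degree. There is a constant $C_\partial=C_\partial(\Omega,N)$ such that no triple satisfies both of the following:

$\bullet_{int}$ $\cS(T)+\frac14\scal>0$ on $\Omega$;

$\bullet_{\partial}$ on $\partial\Omega$, the field $Z$ is tangent to the boundary, $H=|H|N$ and $|H|\geq C_\partial$.}

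\medskip
The ingredients of the proof are known. Potentials combined with chiral boundary conditions were used for scalar curvature by Cecchini and Zeidler \cite{CZ}. Boundary conditions defined by maps to spheres, and the trace norm, appear in the work of Brendle \cite{Bre} and B\"ar \cite{Bar}. The terms with $\frac1n$ come from Friedrich's inequality \cite{Fr}.

\medskip
{\it Proof.} Let $W=W^+\oplus W^-$ be the complex spinor bundle of $T\Omega\oplus\R^n$, and let $\langle\, ,\rangle$ be the real part of its Hermitian product. Write $\cl(e)$ for Clifford multiplication by $e\in T\Omega$, and $\hcl(w)$ for $\sqrt{-1}$ times Clifford multiplication by $w\in\R^n$. These odd operators anticommute. The first is skew with square $-|e|^2$, and the second is symmetric with square $|w|^2$. The operator $D=\sum\cl(e_i)\nabla_{e_i}$ satisfies $D^2=\nabla^*\nabla+\frac14\scal$.

Let $\nu$ be the outer normal. The even symmetric involution $\Gamma=\cl(\nu)\hcl(N)$ anticommutes with $\cl(\nu)$, and commutes with $\cl(e)$ for $e$ tangent to $\partial\Omega$. Consider smooth solutions of
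\begin{equation}\label{bvp}
D\psi+\hcl(F)\psi=0\ \mbox{ on }\Omega,\qquad\Gamma\psi=-\psi\ \mbox{ on }\partial\Omega .
\end{equation}
We may assume that $F$ is smooth, since $\bullet_{int}$ is a strict inequality.

\medskip
{\it Vanishing.} We first show, without using the degree, that $\bullet_{int}$ and $\bullet_\partial$ force $\psi=0$.

The boundary term in the integrated Lichnerowicz formula is, up to sign, $\langle\mathcal A\psi,\psi\rangle$, where $\mathcal A=\cl(\nu)\sum_{j<n}\cl(e_j)\nabla_{e_j}$ and the $e_j$ are tangent to $\partial\Omega$. The operator $\mathcal A\Gamma+\Gamma\mathcal A$ has order zero, and $2\langle\mathcal A\psi,\psi\rangle=-\langle(\mathcal A\Gamma+\Gamma\mathcal A)\psi,\psi\rangle$. Hence, for some $C_\partial(\Omega,N)$,
\begin{equation}\label{i1}
\int_\Omega|F|^2|\psi|^2=\int_\Omega|D\psi|^2\geq\int_\Omega\big(|\nabla\psi|^2+\tfrac14\scal|\psi|^2\big)-C_\partial\int_{\partial\Omega}|\psi|^2 .
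\end{equation}

For a linear map $M:T\Omega\to\R^n$ put $Q(M)=\sum\langle\cl(e_i)\hcl(Me_i)\psi,\psi\rangle$. The singular value decomposition gives $|Q(M)|\leq|M|_1|\psi|^2$. By Cauchy--Schwarz,
$$\sum_i|\nabla_{e_i}\psi+\langle Z,e_i\rangle\psi|^2\geq\tfrac1n|\cl(Z)\psi-\hcl(F)\psi|^2=\tfrac1n(|Z|^2+|F|^2)|\psi|^2+\tfrac2nQ(F\otimes Z).$$
Expand the left side and integrate by parts, using $\langle Z,\nu\rangle=0$:
\begin{equation}\label{i2}
\int_\Omega|\nabla\psi|^2\geq\int_\Omega\Big(\big(\dv Z-\tfrac{n-1}n|Z|^2+\tfrac1n|F|^2\big)|\psi|^2+\tfrac2nQ(F\otimes Z)\Big).
\end{equation}
Finally, the field $\sum\langle\cl(e_i)\hcl(H)\psi,\psi\rangle e_i$ has divergence
$$Q(dH)-2\langle\hcl(H)D\psi,\psi\rangle=Q(dH)+2\langle F,H\rangle|\psi|^2,$$
and its normal component is $-|H||\psi|^2$. Therefore
\begin{equation}\label{i3}
0=\int_\Omega\big(Q(dH)+2\langle F,H\rangle|\psi|^2\big)+\int_{\partial\Omega}|H||\psi|^2 .
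\end{equation}
The sum of \eqref{i1}, \eqref{i2} and \eqref{i3} gives
$$0\geq\int_\Omega\big(\cS(T)+\tfrac14\scal\big)|\psi|^2+\int_{\partial\Omega}(|H|-C_\partial)|\psi|^2,$$
so $\psi=0$.

\medskip
{\it Index.} We use the following facts from \cite[\S\S7--8]{BB}. A local boundary condition given by an involution with the above commutation relations is elliptic and self-adjoint, and its solutions are smooth. The resulting operator from $W^+$ to $W^-$ is Fredholm, and its index is unchanged by zero order terms and by deformations. The index is additive under cutting along a closed hypersurface, if orthogonally complementary elliptic conditions are imposed on the two sides.

Extend $N$ to a map $\Omega\to\R^n$ with non-degenerate zeros, normalize it away from the zeros, and cut out small balls around them. Impose $\Gamma\psi=-\psi$ on all pieces. The conditions on the two sides of a cut are complementary, because $\nu$ changes sign.

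On the complement of the balls the index is zero, by the vanishing argument for the triple $(\lambda N,\lambda N,0)$ with large $\lambda$. On a ball of local degree one, deform to the Euclidean metric and to $N=\nu$. Then $W=\Lambda^*\mathbb C^n$, graded by parity, $D=d+d^*$, and the boundary condition is $\iota_\nu\psi=0$. So the index is the Euler characteristic $1$, up to a sign depending only on $n$. A reflection of $\R^n$ interchanges $W^\pm$, so a ball of degree $-1$ contributes the opposite sign.

The total index is thus $\pm\deg N\neq0$, and \eqref{bvp} has a non-zero solution. QED.

\subsection{Heavy Triples and the Number $3-\frac2n$.}

For $0<\gamma<\frac n{n-1}$ put $b=\gamma-\frac{n-1}n\gamma^2>0$. As $\gamma$ increases to $\frac n{2(n-2)}\leq\frac n{n-1}$, the number
$$\tfrac4n\gamma^2+4b=4\gamma-4\tfrac{n-2}n\gamma^2$$
tends to $\frac n{n-2}$. The assumption $p>3-\frac2n$ says that $(p-2)\frac n{n-2}>1$. We can therefore fix $\gamma$ and $a>0$ such that
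\begin{equation}\label{param}
\big|a-\tfrac4n\gamma^2\big|<4b\qquad\mbox{and}\qquad q:=a(p-2)>1 .
\end{equation}

Given a map $H$ and a positive $C^2$-function $v$, call $T=(2\gamma v^aH,\,v^aH,\,-\gamma\nabla v/v)$ a {\it heavy triple}. With $G=|\nabla v|/v$ and $\Delta=\dv\nabla$, substitution gives
$$\cS(T)\geq-\gamma\frac{\Delta v}v+bG^2+4bv^{2a}|H|^2-\big|a-\tfrac4n\gamma^2\big|\,v^a|H|G-v^a|dH|_1 .$$
By \eqref{param}, there is $b_0=b_0(n,p)>0$ such that
\begin{equation}\label{heavy}
\cS(T)\geq-\gamma\frac{\Delta v}v+b_0v^{2a}|H|^2-v^a|dH|_1 .
\end{equation}

\section{Oscillators in Small Balls.}

From now on assume that the theorem fails, so that $\scal_g(o)<\kappa_0<\kappa(o)$ for a point $o\in X$ and a number $\kappa_0$.

\subsection{Scalar Curvature as Seen by the Oscillator.}

Take normal coordinates $z$ at $o$ for a smooth metric having the same $2$-jet at $o$ as $g$. Let $r=|z|$, and let $\Ric$ be the Ricci tensor at $o$. We regard $z$ both as a map to $\R^n$ and as a vector field. Then $g_{ij}=\delta_{ij}+O(r^2)$, $\partial g_{ij}=O(r)$, $|z|_g^2=r^2+o(r^4)$, and
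$$\dv z=n-\tfrac13\Ric(z,z)+o(r^2),\qquad|dz|_1=n+\tfrac16\Ric(z,z)+o(r^2).$$
For $\mu>0$ and $\lambda\geq1$, the field $\xi_0=\lambda(1-\mu r^2)z-\frac14\Ric z$ satisfies
\begin{align*}
\dv\xi_0&=n\lambda-\tfrac\lambda3\Ric(z,z)-(n+2)\mu\lambda r^2-\tfrac14\scal_g(o)+o(1)(1+\lambda^2r^4),\\
|\xi_0|_g^2&=\lambda^2r^2-\tfrac\lambda2\Ric(z,z)-2\mu\lambda^2r^4+o(1)(1+\lambda^2r^4),
\end{align*}
where $o(1)\to0$ as $r\to0$, uniformly in $\lambda$. The terms with $\Ric(z,z)$ cancel in $\cS_0$:
$$\cS_0(\lambda z,\xi_0)=-\tfrac14\scal_g(o)+\mu\big(2\lambda^2r^4-(n+2)\lambda r^2\big)+o(1)(1+\lambda^2r^4).$$
Fix first a small $\mu$, and then a small $\ell<1/10$, so that for all $\lambda\geq1$
\begin{equation}\label{gap}
\cS_0(\lambda z,\xi_0)+\tfrac14\kappa_0\geq\mu(1+\lambda^2r^4)\quad\mbox{on }B=\{r\leq5\ell\}.
\end{equation}
We also arrange that $\kappa>\kappa_0$ on $B$ and, by Sard's theorem, that all $f_k$ are transversal to $\partial B$.

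\medskip
{\it On Constants.} The remaining parameters will be chosen in the order
$$\lambda;\qquad\eta_1,\eta,\varepsilon;\qquad\delta;\qquad A;\qquad\tau;\qquad k,y,s .$$
The positive constants $c_0,C_0,C_1,C_2,K$ depend on none of them. Constants $c,C$ may depend on $\lambda,\eta_1,\eta,\varepsilon$, and constants $C'$ also on $\delta$ and $A$. None of these constants depends on $\tau,k,y,s$.

\subsection{The Model Triple.}

Let $\alpha_j=\alpha(r/\ell-j)$, so that $\alpha_j=1$ for $r\leq j\ell$ and $\alpha_j=0$ for $r\geq(j+1)\ell$. For $|y|<\ell/2$ and $0<s<\ell/4$ define on $B$
$$t=(|z-y|^2+s^2)^{1/2},\qquad\zeta=\alpha_4+s(1-\alpha_4),\qquad\rho=t\zeta\leq t<1 .$$
The function $\rho$ is our local length scale. It is small near $y$ and near $\partial B$. With a small $\eta_1>0$ to be chosen, put
\begin{gather*}
H_0=\frac{\lambda z}\zeta,\qquad F_0=\big(\alpha_2+2\gamma(1-\alpha_2)\big)H_0,\qquad\xi=\alpha_1\Big(\xi_0+\eta_1\frac{z-y}{t^2}\Big),\\
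H_1=\alpha_1\lambda\frac{z-y}{t^2}+(1-\alpha_1)H_0 .
\end{gather*}
For $r\geq3\ell$ we have $(F_0,H_0,\xi)=(2\gamma H_1,H_1,0)$. Since $\langle z-y,z\rangle\geq r^2/2$ for $r\geq\ell$, the two summands of $H_1$ do not cancel. Thus
\begin{equation}\label{H1}
|d\rho|\leq C_0,\qquad\rho^2|dH_1|_1\leq C_0\lambda,\qquad\rho|H_1|\geq c_0\lambda\ \mbox{ where }|z-y|\geq s .
\end{equation}
Also,
\begin{equation}\label{size}
\rho\big(|F_0|+|H_0|+|H_1|+|\xi|\big)+\rho^2\big(|dH_0|_1+|\dv\xi|\big)\leq C .
\end{equation}

\textbf{Model Lemma.} {\it For every sufficiently large $\lambda$ there are $\eta_1,\eta>0$ such that, for all $y$ and $s$,
$$\rho^2\big(\cS(F_0,H_0,\xi)+\tfrac14\kappa_0\big)\geq\eta\quad\mbox{on }B.$$}

{\it Proof.} Where $r\geq2\ell$ we have $\xi=0$, $H_0=H_1$, and $F_0=xH_1$ with $x$ between $1$ and $2\gamma$. By concavity, $2x-\frac{n-1}nx^2\geq\min(1,4b)$. So $\rho^2\cS\geq\min(1,4b)c_0^2\lambda^2-C_0\lambda$, which suffices for large $\lambda$.

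Where $r\leq2\ell$ we have $\rho=t$ and $F_0=H_0=\lambda z$, and we use \eqref{S0}. Replacing $\xi_0$ by $\alpha_1\xi_0$ does nothing for $r\leq\ell$. Elsewhere it lowers $\cS_0$ by at most $O(\lambda)$, which is absorbed by the term $\mu\lambda^2r^4$ in \eqref{gap}. Hence $\cS_0(\lambda z,\alpha_1\xi_0)+\kappa_0/4\geq\mu$ for large $\lambda$.

The Euclidean divergence of $(z-y)/t^2$ is at least $(n-2)t^{-2}\geq t^{-2}$. So adding the field $\eta_1\alpha_1(z-y)/t^2$ changes $\cS_0$ by at least
$$\eta_1(t^{-2}-Ct^{-1})-C\eta_1^2t^{-2},$$
with $C$ independent of $\eta_1$. For small $\eta_1$ this is at least $\frac12\eta_1t^{-2}-\mu$. QED.

\subsection{Pulling Back.}

Write $f=f_k$ and $\Omega=f^{-1}(B)$. This is a compact spin manifold, and the map $N=(z/r)\circ f$ on $\partial\Omega$ has non-zero degree. We may assume that $g_k$ is smooth on $\Omega$, because the hypotheses survive sufficiently small $C^2$-perturbations of the $g_k$.

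Functions and $\R^n$-valued maps on $B$ keep their names when composed with $f$. The field $\xi$ is pulled back as an $(n-1)$-form: define $Z_0$ by $\iota_{Z_0}\vol_{g_k}=f^*(\iota_\xi\vol_g)$. Then
$$\dv Z_0=J\cdot(\dv\xi)\circ f,\qquad|Z_0|\leq|\Lambda^{n-1}df|\,|\xi| .$$

Let $T_0=(F_0,H_0,Z_0)$. The value of $\rho^2\cS(T_0)$ at a point is a locally Lipschitz function of $df$ and of the tensors bounded in \eqref{size}. In particular, it involves no derivatives of $g_k$. When $df$ is an orientation preserving isometry, it equals the model value. So we can fix $\varepsilon>0$ such that, wherever $\dis(f)\leq2\varepsilon$,
$$\rho^2\big(\cS(T_0)+\tfrac14\kappa_0\big)\geq\eta/2,\qquad J\geq\tfrac12,\qquad\tfrac12\leq\sigma_i\leq2 .$$

Define the {\it defect density} to be the Lipschitz function
$$\beta=\big(1-\alpha(\dis(f)/\varepsilon-1)\big)e_p(f)+(\kappa_0-\scal)_+^{p/2},$$
and put $m=1+|df|+|\Lambda^{n-1}df|$. Where $\dis(f)\geq2\varepsilon$ we have $\beta\geq e_p\geq\max(1,|J|)$, since $|J|\leq|\Lambda^{n-1}df|^{n/(n-1)}$. As $p>2$, it follows that on all of $\Omega$
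\begin{gather}
|df|^2\leq4+\beta^{2/p},\qquad\scal\geq\kappa_0-\beta^{2/p},\label{b1}\\
m^2+|J|\leq C(1+\beta),\qquad1\leq2J+3\beta,\label{b2}\\
\rho^2\big(\cS(T_0)+\tfrac14\scal\big)\geq\eta/4-C\beta .\label{b3}
\end{gather}
In \eqref{b3} we used $\beta^{2/p}\leq\eta+C\beta$.

For functions on $\Omega$ put
$$\|u\|=\sup_{R>0}R^{-n}\int_{\{R\leq t\leq2R\}}|u| .$$

{\it Choice of the Centre. For every $\tau\in(0,1)$ there are $k,y,s$ such that

$\bullet_{\tau}$ $\|\beta\|\leq\tau^2$;

$\bullet_{y}$ over the ball $\{|z-y|<2s\}$, the map $f$ is a finite trivial covering and $\beta=0$;

$\bullet_{s}$ $5\ell\lambda/s\geq C_\partial(\Omega,N)$.}

\medskip
{\it Proof.} By $\bullet_{def}$, \eqref{curv} and $\min_B\kappa>\kappa_0$, both $\int_\Omega\beta$ and the volume of $\operatorname{supp}\beta$ tend to zero as $k\to\infty$. By \eqref{b2} and the area formula, so does the measure of $f(\operatorname{supp}\beta)$. By the Hardy--Littlewood maximal inequality for the measure $f_*(\beta\,d\vol_{g_k})$, the set of points $y$ where
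$$\sup_{R>0}R^{-n}\int_{\{|z-y|\leq2R\}}\beta>\tau^2$$
has measure at most $C\tau^{-2}\int_\Omega\beta$. For large $k$, take a regular value $y$ of $f$ outside both sets, with $|y|<\ell/2$. Then $\bullet_\tau$ holds for all $s$, and the other two conditions hold for small $s$. QED.

\section{Screening the Defects.}

We shall replace $T_0$ by a heavy triple where a potential $\phi$ generated by $\beta$ is large. The transition between the two triples creates a new error, which has to be added to the source of $\phi$. The difficulty is to show that this feedback does not spread to the fibre over $y$, where $H_1$ vanishes. No uniform Sobolev inequality is available on $\Omega$, so we use the one on $B$.

\subsection{The Screening Potential.}

Let $\vartheta(\phi)=1-\alpha(2\phi-1)$. This function is non-decreasing, vanishes for $\phi\leq1/2$, and equals $1$ for $\phi\geq1$.

\medskip
\textbf{Screening Lemma.} {\it There is a constant $K$ with the following property. Let $0<\delta\leq1\leq A$, let $\tau$ be sufficiently small, and assume $\bullet_\tau$ and $\bullet_y$. Then there is a non-negative $\phi\in C^2(\Omega)$ such that
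\begin{equation}\label{pde}
-\rho^2\Delta\phi+K\phi(1+\delta\phi)^{2a}=A\beta(1+\phi)^{1-q}+A\theta,\qquad\partial_\nu\phi=0,
\end{equation}
with $\theta=\alpha_3\vartheta(\phi)$, and such that $\phi\leq1$ wherever $|z-y|\leq s$.}

\medskip
{\it Proof.} First let $\theta:\Omega\to[0,1]$ be any given Lipschitz function. Zero is a subsolution of \eqref{pde}, and a large constant independent of $\theta$ is a supersolution. The function $K\phi(1+\delta\phi)^{2a}-A\beta(1+\phi)^{1-q}$ is strictly increasing in $\phi\geq0$. Hence \eqref{pde} has a unique solution $\phi_\theta\geq0$ in $C^{2,1/2}(\Omega)$, and it increases with $\theta$. By the strong maximum principle and Hopf's lemma, on each component of $\Omega$ it is either positive or identically zero. Components of the latter kind are omitted from the integrals involving $\phi$.

Assume that $\|\theta\|\leq\tau$, and write $\phi=\phi_\theta$.

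\medskip
(I) {\it Energy on All Scales.} For $R>0$ let $w=R(R+t)^{-n-1}$. Summing over dyadic shells gives $\int w|u|\leq C\|u\|$. By \eqref{H1} and $\rho\leq t$, the gradient of $w\rho^2$ is bounded by a fixed multiple of $w\rho|df|$.

Multiply \eqref{pde} by $w\phi^{q-1}$, integrate by parts, and absorb half of the gradient term. With \eqref{b1} this gives
\begin{multline*}
\frac{q-1}2\int w\rho^2\phi^{q-2}|\nabla\phi|^2+K\int w\phi^q(1+\delta\phi)^{2a}\\
\leq\int w\Big(C_1(4+\beta^{2/p})\phi^q+A\beta+A\theta\phi^{q-1}\Big).
\end{multline*}
Since $qp/(p-2)=q+2a$ and $\theta\leq1$, Young's inequality yields
$$C_1\beta^{2/p}\phi^q\leq\delta^{2a}\phi^{q+2a}+C'\beta,\qquad A\theta\phi^{q-1}\leq\phi^q+C'\theta .$$
Take $K=4C_1+3$. Then, for all $R>0$,
\begin{equation}\label{energy}
\int w\big(\rho^2\phi^{q-2}|\nabla\phi|^2+\phi^q\big)\leq C'(\|\beta\|+\|\theta\|)\leq C'\tau .
\end{equation}

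(II) {\it The New Source is Small: $\|\alpha_3\vartheta(\phi)\|\leq\tau$.} Only $R\leq1$ matters, since $t<1$. Fix a smooth $\omega:\R\to[0,1]$ equal to $1$ on $[1,2]$ and supported in $[1/2,4]$. The function $u=\omega(t/R)\alpha_3\vartheta(\phi)$ is supported in
$$E=\{\phi\geq1/2,\ \ R/2\leq t\leq4R,\ \ r\leq4\ell\}.$$
On $E$ we have $\rho=t$ and $w\geq cR^{-n}$, and $\vartheta'(\phi)$ vanishes unless $1/2\leq\phi\leq1$. So \eqref{energy}, $\bullet_\tau$ and \eqref{b2} give
\begin{equation}\label{E}
\int_E(m^2+|J|)\leq C'\tau R^n,\qquad\int|\nabla u|^2\leq C'\tau R^{n-2}.
\end{equation}

Push $u$ forward to $B$ by setting $\bar u(z)=\sum_{f(x)=z}u(x)\operatorname{sign}J(x)$ at the regular values. This function is supported in $f(E)$, away from $\partial B$. For every $(n-1)$-form $\varpi$ on $B$, the area formula and Stokes' theorem give
$$\int_B\bar u\,d\varpi=\int_\Omega u\,f^*d\varpi=-\int_\Omega du\wedge f^*\varpi .$$
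By \eqref{E}, the total variation of $\bar u$ is therefore at most $\int_E|\nabla u|\,m\leq C'\tau R^{n-1}$. Also $\vol f(E)\leq\int_E|J|\leq C'\tau R^n$. H\"older's inequality and the Euclidean embedding $BV\subset L^{n/(n-1)}$ now show that
$$\int_\Omega uJ=\int_B\bar u\leq\big(\vol f(E)\big)^{1/n}\|\bar u\|_{L^{n/(n-1)}}\leq C'\tau^{1+1/n}R^n .$$
Since $1\leq2J+3\beta$, we get $\int u\leq C'(\tau^{1+1/n}+\tau^2)R^n$. For small $\tau$ this is at most $\tau R^n$, as claimed.

\medskip
(III) {\it Iteration.} Put $\theta_0=0$ and $\theta_{i+1}=\alpha_3\vartheta(\phi_{\theta_i})$. The $\theta_i$ and the $\phi_{\theta_i}$ increase, and $\|\theta_i\|\leq\tau$ by (II). The $\phi_{\theta_i}$ are uniformly bounded. By the $W^{2,n+1}$ and Schauder estimates on the fixed manifold $\Omega$, they are bounded in $C^{2,1/2}$. Their limit $\phi$ solves \eqref{pde} with $\theta=\alpha_3\vartheta(\phi)$. We have $\|\theta\|\leq\tau$, so \eqref{energy} holds.

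\medskip
(IV) {\it The Fibre over $y$.} Consider a sheet over $\{|z-y|<2s\}$. There $\beta=0$, so $g_k$ is uniformly comparable to the Euclidean metric, and $-\Delta\phi\leq As^{-2}\theta$. The local maximum estimate for divergence form operators \cite[Theorem 8.17]{GT} has a constant depending only on $n$, $q$ and the ellipticity bounds. It gives
$$\sup_{|z-y|\leq s}\phi\leq C\Big(s^{-n}\int\phi^q\Big)^{1/q}+CA\Big(s^{-n}\int\theta^n\Big)^{1/n},$$
with the integrals taken over the sheet. On the sheet $s\leq t\leq3s$. By \eqref{energy} with $R=s$, and by $\|\theta\|\leq\tau$, the right side is at most $C'(\tau^{1/q}+\tau^{1/n})$. This is at most $1$ for small $\tau$. QED.

\subsection{Proof of the $p$-Limit Theorem.}

With $\phi$ as in the Screening Lemma, put
$$v=1+\delta(\phi+1-e^{-\phi}),\qquad\chi=1-\alpha(\phi-1).$$
Thus $\chi=0$ for $\phi\leq1$, and $\chi=1$ for $\phi\geq2$. Define $T=(F,H,Z)$ by
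\begin{gather*}
F=v^a\big((1-\chi)F_0+2\gamma\chi H_1\big),\qquad H=v^a\big((1-\chi)H_0+\chi H_1\big),\\
Z=(1-\chi)Z_0-\gamma\nabla v/v .
\end{gather*}
On $\partial\Omega$ we have $H=v^a\lambda z/s$, $Z_0=0$ and $\partial_\nu v=0$. So $\bullet_s$ implies $\bullet_\partial$. We shall show that $\bullet_{int}$ holds as well, that is,
$$\Sigma:=\rho^2\big(\cS(T)+\tfrac14\scal\big)>0 .$$

We have $v\geq1+\delta\phi\geq\delta(1+\phi)$ and $\Delta v=\delta(1+e^{-\phi})\Delta\phi-\delta e^{-\phi}|\nabla\phi|^2$. So \eqref{pde} gives
$$-\rho^2\frac{\Delta v}v\geq\frac\delta v\Big(A\beta(1+\phi)^{1-q}+A\theta+e^{-\phi}\rho^2|\nabla\phi|^2\Big)-2K\frac{\delta\phi}vv^{2a}.$$
In particular,
\begin{align}
-\rho^2\Delta v/v&\geq\delta^qA\beta v^{-q}-2Kv^{2a}&&\mbox{everywhere},\label{v1}\\
-\gamma\rho^2\Delta v/v&\geq c\delta\big(A\beta+A\theta+\rho^2|\nabla\phi|^2\big)-C\delta&&\mbox{where }\phi\leq2.\label{v2}
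\end{align}

{\it The Heavy Region: $\phi>2$ or $r>3\ell$.} Here $T$ is the heavy triple built from $H_1$ and $v$, and $|z-y|\geq s$ by the Screening Lemma. By \eqref{heavy}, \eqref{H1}, \eqref{b1} and \eqref{v1},
$$\Sigma\geq\gamma\delta^qA\beta v^{-q}+(b_0c_0^2\lambda^2-2\gamma K)v^{2a}-C_0\lambda v^a|df|-|\kappa_0|-\beta^{2/p}.$$
Bound $C_0\lambda v^a|df|$ by $\frac12b_0c_0^2\lambda^2v^{2a}$ plus a fixed multiple of $|df|^2\leq4+\beta^{2/p}$. Since $q=a(p-2)$, separating the cases $\beta^{1/p}\leq v^a$ and $\beta^{1/p}\geq v^a$ shows that
$$\beta^{2/p}\leq v^{2a}+\beta v^{-q}.$$
Consequently,
\begin{equation}\label{r1}
\Sigma\geq(\gamma\delta^qA-C_2)\beta v^{-q}+\big(\tfrac12b_0c_0^2\lambda^2-C_2\big)v^{2a}.
\end{equation}

{\it The Light Region: $\phi\leq1$ and $r\leq3\ell$.} Here $\chi$ and $d\chi$ vanish, $|v-1|\leq2\delta$, and $|\nabla v|\leq2\delta|\nabla\phi|$. The terms of $\cS(T)$ that are quadratic in $\nabla v$ add up to $b|\nabla v|^2/v^2\geq0$. Estimating the other changes by \eqref{size}, we get
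$$\rho^2\cS(T)\geq\rho^2\cS(T_0)-\gamma\rho^2\Delta v/v-C\delta m\big(1+\rho|\nabla\phi|\big).$$
The gradient term in \eqref{v2} absorbs the last term, at the cost of $C\delta m^2\leq C\delta(1+\beta)$. By \eqref{b3},
\begin{equation}\label{r2}
\Sigma\geq\eta/4-C\delta+(c\delta A-C)\beta .
\end{equation}

{\it The Transition Region: $1\leq\phi\leq2$ and $r\leq3\ell$.} Here $\theta=1$. Discard $b|\nabla v|^2/v^2$ again, and bound all other terms except $\Delta v$ by \eqref{H1}, \eqref{size}, \eqref{b1} and \eqref{b2}:
$$\Sigma\geq-\gamma\rho^2\Delta v/v-C\big(1+\beta+m\rho|\nabla\phi|\big).$$
Absorbing the last term by \eqref{v2} now costs $Cm^2/\delta$, so
\begin{equation}\label{r3}
\Sigma\geq(c\delta A-C/\delta)(1+\beta).
\end{equation}

{\it Conclusion.} Choose $\lambda$ so that the Model Lemma holds and $\frac12b_0c_0^2\lambda^2>C_2$. This fixes $\eta_1,\eta,\varepsilon$. Next choose $\delta$ so that $C\delta<\eta/4$ in \eqref{r2}. Then choose $A$ so that the three coefficients containing it in \eqref{r1}--\eqref{r3} are positive. Finally, choose $\tau$ by the Screening Lemma, and $k,y,s$ as in section 3.3.

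Then $\Sigma>0$ on all of $\Omega$, which contradicts the Obstruction Lemma. QED.

\section{Remaining Problems.}

{\it Integrability on a Fixed Manifold.} The examples in section 1.3 use maps that are not diffeomorphisms. They do not show that the exponent $\frac{n+1}2-\frac1n$ in the Measure Limit Corollary is optimal. Does convergence of $g_k$ and $g_k^{-1}$ in $L^{n/2}$ suffice?

\medskip
{\it Closed Manifolds.} If the $X_k$ are closed and $\scal_{g_k}\geq\kappa\circ f_k$ pointwise, can $p$ be lowered to $2$? Is the term $|\Lambda^{n-1}df|^2$ in $e_p$ needed?

\medskip
{\it Spin.} The proof only needs the preimages of small balls to be spin. Does the theorem hold when the defects carry non-spin topology?

\end{document}
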